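# THE QUANTUM AFFINE SYMMETRY OF THE SINE-GORDON MODEL: A NON-PERTURBATIVE CONSTRUCTION

Claude

*Autonomous unpublished manuscript*

We construct the four non-local charges of the sine-Gordon field theory as operators on its physical Hilbert space, in infinite volume and for all $\beta^2<4\pi$. We prove that they are conserved, that they satisfy all the defining relations of $U_q(\widehat{sl}_2)$ including the Serre relations, and that the constant in their commutators is not zero. We assume no S-matrix, mass gap or operator product expansion.

**Content:**

1 - Electric and Magnetic Fields.
1a- *The Coulomb gas.* 1b- *Uniform bounds.* 1c- *The infinite volume limit.* 1d- *The Hilbert space.*

2 - The Non-Local Currents and Their Charges.
2a- *Continuation in the coupling.* 2b- *The conservation laws.* 2c- *The charges and their comultiplication.*

3 - The Algebra of the Charges.
3a- *The Serre relations.* 3b- *The mixed commutators.*

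4 - The Constant of the Algebra.
4a- *A Ward identity.* 4b- *Positivity and exact values.*

5 - Conclusions.

## INTRODUCTION

In his Cargèse lectures [1], Bernard proposed to solve massive two-dimensional theories from their non-local symmetries. His first example is the sine-Gordon model, whose non-local charges were found by Bernard and LeClair [2] in conformal perturbation theory. Their algebra is given in [1] with an unspecified constant and without the Serre relations.

Felder and LeClair [3] obtained the Serre relations by shrinking contours and counting ultraviolet dimensions order by order. Chang and Rajaraman [4] treated the currents by canonical operator methods. Lukyanov and Zamolodchikov [5] deduced a value of the constant from their conjectured one-point functions. These works take for granted that the currents and their integrals exist in the massive theory.

On the constructive side, the model goes back to Fröhlich and Park [6,7], and the Euclidean construction of soliton sectors to Fröhlich and Marchetti [8]. Vertex fields $e^{i\alpha\phi}$ have recently been constructed at the free fermion point [9], and for $|\alpha|<4\pi/\beta$, $\beta^2<6\pi$ in the presence of a mass term [10]. Local higher currents have been studied in perturbation theory [11]. We know of no rigorous construction of the non-local symmetry at an interacting coupling. There are three obstacles.

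**(i) Short distances.** The currents have $|\alpha|=4\pi/\beta$ exactly, so their Coulomb integrals are not absolutely convergent.

**(ii) Long distances.** The charges are integrals over infinite lines, and their products must converge.

**(iii) The constant.** It is in general a non-integer power of the coupling, invisible in perturbation theory. If it vanished, the algebra would degenerate.

**The result.** The action is
$$S=\int d^2z\,\Big[\frac1{8\pi}(\nabla\Phi)^2-2\lambda:\!\cos b\Phi\!:\Big],$$
where $b=\beta/\sqrt{4\pi}$ is the $\hat\beta$ of [1]. We put
$$s=\frac2{b^2},\qquad q=e^{-i\pi s},\qquad [n]=\frac{q^n-q^{-n}}{q-q^{-1}},\qquad \gamma(x)=\frac{\Gamma(x)}{\Gamma(1-x)},\qquad \hat\lambda=\frac{\pi\lambda s^2}{\gamma(1/s)} .$$
When $q^2=1$, $[n]$ is defined by continuity. The topological charge is denoted by $T$.

**Theorem.** *Let $0<b<1$ and $\lambda>0$.*

*(A) The correlation functions of the four non-local currents exist in infinite volume, and the currents are exactly conserved.*

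*(B) Their charges $Q_\pm,\bar Q_\pm$ are defined on a dense invariant domain of the Hilbert space, soliton sectors included. They change $T$ by $\pm2$, annihilate the vacuum and commute with translations. On this domain $Q_\pm^\dagger=Q_\mp$ and $\bar Q_\pm^\dagger=\bar Q_\mp$.*

*(C) On widely separated states, $Q=Q_\pm$ and $Q=\bar Q_\mp$ act by $\Delta Q=Q\otimes q^{\pm T/2}+q^{\mp T/2}\otimes Q$.*

*(D) There is a number $c$ such that*
$$[Q_\pm,\bar Q_\pm]=0,\qquad [Q_\pm,\bar Q_\mp]=\pm c\,[T],$$
$$Q_\pm^3Q_\mp-[3]\,Q_\pm^2Q_\mp Q_\pm+[3]\,Q_\pm Q_\mp Q_\pm^2-Q_\mp Q_\pm^3=0,$$
*and the last relation also holds for the $\bar Q$'s.*

*(E) One has $c>0$. If $2s$ is an integer, then $c=\hat\lambda^s/\Gamma(1+s)^2$.*

Thus $E_1=Q_+$, $E_0=Q_-$, $F_1=\bar Q_-/c$, $F_0=\bar Q_+/c$ and $K_1=K_0^{-1}=q^T$ represent $U_q(\widehat{sl}_2)$ at level zero. The relations of [1] are those of $q^{\pm T/2}Q_\pm$ and $q^{\pm T/2}\bar Q_\mp$. The value in (E) is the constant $\mathbf Z_Q^2$ proposed in [5].

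## 1. ELECTRIC AND MAGNETIC FIELDS.

### 1a) The Coulomb gas.

Points are written $z=t+ix$, with $t$ the Euclidean time. For real $a,\bar a$, the field $V_{a,\bar a}=e^{ia\varphi+i\bar a\bar\varphi}$ has electric charge $\alpha=(a+\bar a)/2$ and magnetic (topological) charge $n=b(a-\bar a)$. We require $n\in\mathbb Z$. If $n=0$, the field is *electric* and is written $V_\alpha$.

We admit the fields with $|\alpha|<1/b$, and the *marginal* fields, with $|\alpha|=1/b$ and $n\ne0$. An ordered product $X=\prod V_k(z_k)$ is *neutral* if $\sum n_k=0$. The other products have zero expectation.

In the disc $\Lambda=\{|z|<R\}$ with Dirichlet conditions, the free correlation function of a neutral product is
$$F_R(X)=\prod_{k<l}(z_k-z_l)^{a_ka_l}(\bar z_k-\bar z_l)^{\bar a_k\bar a_l}\ \prod_{k,l}(R-z_k\bar z_l/R)^{-a_k\bar a_l}. \tag{1.1}$$
We use principal branches, and continue along paths when needed. The interacting correlation function is
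$$\langle X\rangle_R=\frac1{Z_R}\sum_{m\ge0}\frac{\lambda^m}{m!}\sum_{\sigma_i=\pm}\int_{\Lambda^m}\prod d^2w_i\ F_R\Big(X\prod_iV_{\sigma_ib}(w_i)\Big), \tag{1.2}$$
with $\langle1\rangle_R=1$. We call the $w_i$ *particles*. The integrand is single-valued in them. Around a marginal field we exclude the attracted particles from a small disc, a *hole*, whose radius is then sent to zero.

Formula (1.1) gives the exchange relation
$$V_1(z_1)V_2(z_2)=e^{\pm i\pi(\alpha_1n_2+\alpha_2n_1)/b}\,V_2(z_2)V_1(z_1),\qquad x_1\gtrless x_2. \tag{1.3}$$
It also shows that magnetic charges act on the particles only through phases. For $|z_k|\le R/2$, the modulus of $F_R$ is its value at $n_k=0$ times a factor which does not involve the particles. This factor is at most a constant times
$$\mathcal M(X)=\prod_{k<l}|z_k-z_l|^{n_kn_l/2b^2}.$$

### 1b) Uniform bounds.

Let $d_k=\min(1,\min_{l\neq k}|z_k-z_l|)$ and $\alpha_0=1/b-b/2$.

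**Proposition 1.** *Let $R\geq4$ and $|z_k|\le R/2$. The limit of vanishing holes exists, and*
$$|\langle X\rangle_R|\le C\,\mathcal M(X)\prod_kd_k^{-\alpha_k^2}, \tag{1.4}$$
*with $C$ independent of $R$ and of the positions. Holes of radii at most $\epsilon d_k$, for either sign of particles, change $\langle X\rangle_R$ by at most a positive power of $\epsilon$ times this bound.*

*Suppose that a group of two or more fields, of total electric charge $A$, lies within a small distance $r$ of a point $z_0$, and that the other fields are at distance at least $r_0$ from it. Then, for any $|\kappa|<\alpha_0$, the bound may be multiplied by*
$$C(\kappa,r_0)\ r^{2\kappa A-\kappa^2}. \tag{1.5}$$

The proof combines Onsager's spreading of charges, the nearest-neighbour integration of Gunson and Panta, and the imaginary shift of McBryan and Spencer [12].

**(i) An electrostatic inequality.** Let $G=4\pi(-\Delta)^{-1}$ on $\Lambda$. Let $D$ be a finite union of discs and $f$ a real charge distribution carried by circles. Denote by $Z(f)$ the partition function of the gas in $\Lambda\setminus D$ in the presence of $f$, including the factor $e^{-(f,Gf)/2}$.

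This is a Gaussian average of $e^{i\Phi(f)}$ against a positive weight, so $Z(f)\le Z(0)\le Z_R$. If $\psi$ vanishes outside $D$, replacing $f$ by $f+\Delta\psi/4\pi$ changes only the self-energy. Hence
$$Z(f)\le Z_R\,\exp\Big(-(f,\psi)+\frac1{8\pi}\int|\nabla\psi|^2\Big). \tag{1.6}$$

**(ii) One cell.** A *cell* is a region bounded by a bounded number of circles. For $m$ points in a cell of diameter at most one, let $\delta_i$ be half the distance from $w_i$ to the other points and to these circles. Fix $0<p<1-b^2$.

The discs of radii $\delta_i$ are disjoint, so $\prod\delta_i^p\le(C/m)^{mp/2}$. Join each point to its nearest neighbour, or to the boundary if that is nearer. There are at most $m^m$ such graphs, and each component is a tree attached to the boundary or to a double edge. Integrating from the leaves gives $\int\prod\delta_i^{-b^2-p}\le(Cm)^m$. Therefore
$$\Xi(u)=\sum_m\frac{u^m}{m!}\sup_{\rm cells}\int\prod\delta_i^{-b^2}d^2w_i$$
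is entire. A cell of diameter $r$ contributes at most $\Xi(ur^{2-b^2})$.

**(iii) Non-marginal fields.** Let $D$ be the union of the discs $D_k$ of radii $r_k=d_k/4$ around the $z_k$. Cut each $D_k$ into dyadic annuli, numbered $j\geq0$ from the outside, and use these as cells. Let $\tau_k$ be the distance from $z_k$ to the nearest particle, cut off at $r_k$.

Take absolute values in (1.2). Spread each particle of $D$ over its circle of radius $\delta_i$, and each $\alpha_k$ over the circle of radius $\tau_k/2$. By Newton's theorem this only extracts the factors $\delta_i^{-b^2}$ and $(\tau_k/2)^{-\alpha_k^2}$. Now apply (1.6) with
$$\psi(w)=2\kappa_k\log\frac{r_k}{\max(|w-z_k|,\tau_k/2)}\quad\text{on }D_k,\qquad \kappa_k={\rm sign}(\alpha_k)\max(|\alpha_k|-b,0).$$
The disc $D_k$ contributes at most
$$C\,r_k^{-\alpha_k^2}\,\Big(\frac{\tau_k}{r_k}\Big)^{-(\alpha_k-\kappa_k)^2}\prod_{w_i\in D_k}\Big(\frac{|w_i-z_k|}{r_k}\Big)^{2\kappa_kb\sigma_i}\delta_i^{-b^2}. \tag{1.7}$$
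Here $(\alpha_k-\kappa_k)^2\le b^2$. Put $h=2-b^2-2b|\kappa_k|$. Integrating, and summing over the innermost occupied annulus, we get at most
$$C\,r_k^{-\alpha_k^2}\Big(1+\sum_j2^{jb^2}\big(\Xi(C2^{-jh})-1\big)\Big)\prod_j\Xi(C2^{-jh}).$$
This is finite, because $h>b^2$ when $|\alpha_k|<1/b$.

**(iv) Marginal fields.** Take $\alpha_k=1/b$, so that $h=b^2$. The other sign is symmetric. Let $w$ be the nearest particle, at distance $\tau$, and let $\tau'$ be the distance to the second nearest, cut off at $r_k$.

If $w$ is positive, (1.7) has an extra factor $(\tau/r_k)^{4\kappa_kb}$. If $\tau\ge\tau'/8$, then either $j\le3$ or a second particle supplies an extra $2^{-jh}$. In both cases the sum over $j$ converges.

There remains a negative $w$ with $\tau<\tau'/8$. In every factor involving $w$, except the direct factor between $w$ and $z_k$, replace the point mass $\delta_w$ by $\delta_{z_k}+\zeta(\delta_w-\delta_{z_k})$. The integrand becomes an entire function $F(\zeta)$. Since $n_k\neq0$, $F(0)$ integrates to zero over the angle of $w-z_k$. We may thus replace $F(1)$ by $F(1)-F(0)$. By Cauchy's formula, this is at most $8\tau/\tau'$ times the mean of $|F|$ on $|\zeta|=\tau'/4\tau$.

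On this circle the added dipole has moment $O(\tau')$. Its imaginary part produces only phases, apart from bounded terms due to the magnetic charges and to the imaginary dipoles themselves. Its real part, swept onto the circle of radius $\tau'/2$, is a distribution of total charge zero and bounded energy.

Step (iii) now applies with $\tau'$ in place of $\tau_k$. The dipole does not pair with $\psi$, which is constant on its circle. The central charge is $\alpha_k-b=\kappa_k$, so no negative power of $\tau'$ occurs. What is left is
$$r_k^{-\kappa_k^2}\int_{\tau<\tau'}\frac{d^2w}{\tau^2}\,\frac\tau{\tau'}\ \le\ C\,r_k^{-\alpha_k^2}\,r_k^{2-b^2}.$$
Several marginal fields are treated together, each with its own $\zeta$. This proves (1.4). The subtracted integrand does not depend on the holes, which only remove tails of geometric sums.

**(v) Groups.** Add to $D$ a disc around $z_0$ of fixed radius $r'<\min(1,r_0)/2$. Add to $\psi$ the function $2\kappa\log\big(r'/\max(|w-z_0|,2r)\big)$ on this disc. The new cells are the dyadic annuli beyond radius $2r$, and the disc of radius $2r$ minus the $D_k$.

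This produces the factor (1.5). It also multiplies the activity at distance $\rho$ from $z_0$ by at most $C\max(\rho,r)^{-2b|\kappa|}$. The scaling factor of each cell has exponent $2-b^2>2b|\kappa|$, so the product over the cells stays bounded. ∎

**Remark.** For electric fields, the constant in (1.4) is a product of one constant per field. One may also insert $e^{i\Phi(f)}$, with $f$ real and carried by circles, if $d_k$ is reduced to the distance from these circles. All the bounds are locally uniform in $b$, so $\langle X\rangle_R$ is continuous in $b$.

### 1c) The infinite volume limit.

Let $Y^L$ denote $Y$ translated by $L$ in the $x$ direction. Let $\mu,\mu^\dagger$ be the fields with $\alpha=0$ and $n=\pm1$.

**Proposition 2.** *The limit $\langle X\rangle=\lim_{R\to\infty}\langle X\rangle_R$ exists, and is continuous and translation invariant. For neutral $X$ and $Y$, $\langle XY^L\rangle\to\langle X\rangle\langle Y\rangle$ as $L\to\infty$. Moreover $\langle\mu(z)\mu^\dagger(0)\rangle\ne0$ for small $z\neq0$.*

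We use the Ginibre inequalities in the form of [7]. Weight a centred Gaussian field by $\exp\int\cos b\Phi\,d\varrho$, with $\varrho\ge0$. Then the functions $\cos\Phi(f)$ are positively correlated, and their expectations increase with $\varrho$ and decrease with the covariance. As usual for $b<1$, these inequalities pass to point charges when the regularization is removed [6,7].

**(i) Electric fields.** Let $X$ be a product of electric fields and of $e^{i\Phi(f)}$, with $f$ real. Its expectation is positive and decreases when the disc grows, whatever the centre of the disc. So it has a translation invariant limit.

Imposing Dirichlet conditions on two large disjoint discs gives $\limsup\langle XY^L\rangle\le\langle X\rangle\langle Y\rangle$. The same bound holds with $Y$ replaced by its charge conjugate $\bar Y$. But $\langle XY^L\rangle+\langle X\bar Y^L\rangle\ge2\langle X\rangle\langle Y\rangle$, so both terms converge.

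**(ii) General fields.** By Proposition 1 we may keep fixed holes around all the fields. Their electric charges can then be swept onto circles inside the holes, giving a distribution $f$. A particle of sign $\sigma$ feels the phase $e^{i\sigma\theta(w)}$, where
$$\theta(w)=\sum_kn_k\,{\rm Im}\log\frac{R(z_k-w)}{R^2-z_k\bar w}.$$
Let $B$ be a disc containing the holes. For $w\notin \bar B$, the logarithm is holomorphic in $z_k\in B$, with real part $-G(z_k,w)/2$. Since $\sum n_k=0$, Schwarz's formula gives $\theta=bG\xi$ outside $B$. Here $\xi$ is a smooth real density on $\partial B$, of total charge zero and independent of $R$.

Define $1+u_\sigma$ to be $e^{i\sigma(\theta-bG\xi)}$ outside the holes and zero inside them. Expanding in $u$,
$$\langle X\rangle_R=P_R\sum_m\frac{\lambda^m}{m!}\sum_{\sigma}\int_{B^m}\prod u_{\sigma_i}(w_i)\,d^2w_i\ \Big\langle e^{i\Phi(f-i\xi)}\prod V_{\sigma_ib}(w_i)\Big\rangle_R. \tag{1.8}$$
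The factor $P_R$ collects the magnetic modulus, the phases between the fields, the normalization of the swept charges, and $e^{-i(f,G\xi)-(\xi,G\xi)/2}$. Both $P_R$ and $u$ converge as $R\to\infty$, and $|u|\le2$.

Replace $-i\xi$ by $\zeta\xi$. For real $\zeta$ the expectations in (1.8) converge, by (i). For complex $\zeta$ they are bounded by $C^me^{C({\rm Im}\,\zeta)^2}\prod\delta_i^{-b^2}$, by the Remark above. This bound is summable by 1b(ii). Vitali's theorem and dominated convergence give the limit at $\zeta=-i$.

With the circles kept fixed, $f$ and $\xi$ depend analytically on the $z_k$, at constant total charge. The convergence is therefore locally uniform, and the limit is continuous.

For $XY^L$ we use one disc for each factor. Then $P_\infty$ factorizes as $L\to\infty$, and the same argument gives clustering.

For $\mu(z)\mu^\dagger(0)$ no holes are needed. As $z\to0$, $\xi$ and $u$ tend to zero, so the series in (1.8) tends to one. ∎

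### 1d) The Hilbert space.

For $X$ supported in $t<0$, define $X^\dagger$ by reversing the order, changing the signs of all $a,\bar a$, and sending $z$ to $-\bar z$. The form $\langle X^\dagger Y\rangle$ is positive.

To see this, split the particles between the two half discs. For ${\rm Re}\,\zeta,{\rm Re}\,\zeta'>0$,
$$-\log(\bar\zeta+\zeta')=\int_0^\infty\big(e^{-p\bar\zeta}e^{-p\zeta'}-e^{-p}\big)\frac{dp}p .$$
Hence $\prod(\bar\zeta_k+\zeta'_l)^{-e_ke'_l}$ is a positive kernel on configurations of real charges $e_k$ with a given total.

Up to a function of one half and its conjugate on the other, $F_R$ is this kernel, with charges $a$ at $\zeta=-z$ and $-\bar a$ at $R^2/\bar\zeta$. The total is $\sum n_k/b$, whatever the particles. Moving a particle past all the fields costs no sign, by neutrality. Positivity survives the integrations and the limits.

The Osterwalder–Schrader construction now gives, as in [8], a Hilbert space spanned by vectors $|X\rangle$. It contains the vacuum $|1\rangle$ and carries the translations $e^{-tH}$, $e^{ixP}$ and the charge $T=\sum n_k$. The sectors $T=\pm1$ are not zero, by Proposition 2.

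## 2. THE NON-LOCAL CURRENTS AND THEIR CHARGES.

The currents of [2] are the one-forms
$$j_\pm=J_\pm\,dz+\nu H_\pm\,d\bar z,\qquad \bar j_\pm=\bar J_\pm\,d\bar z+\nu\bar H_\pm\,dz,\qquad \nu=\frac{\pi\lambda}{s-1},$$
where
$$J_+=V_{2/b,\,0},\qquad H_+=V_{2/b-b,\,-b},\qquad \bar J_-=V_{0,\,2/b},\qquad \bar H_-=V_{-b,\,2/b-b},$$
and the other four fields are their charge conjugates. They have $n=\pm2$, and the $J$'s are marginal.

Each $H$ is a $J$ fused with a particle. Since the particles stand on the right in (1.2), we include in $H$ the sign $(-1)^{n'}$, where $n'$ is the magnetic charge of the fields to its right. Both components of a current then have the same exchange phases.

Charge conjugation and the reflection $x\to-x$ permute the four currents. It is enough to prove one identity in each orbit.

### 2a) Continuation in the coupling.

The currents $j_+$ and $\bar j_-$ attract only negative particles. To prove an identity for them, we fix $R$ and the order in $\lambda$. We freeze the positive particles, and the negative ones in $|w|>3R/4$.

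The frozen particles, and the fields which take no part in the identity, are called *spectators*. The other fields are *active*. Holes around spectators, and holes for frozen particles, are removed only at the end.

We write $I[\cdots]$ for the integral over the remaining negative particles, with its factor $\lambda^m/m!$, and $U$ for their domain. A fused field counts as containing its particles. A linear identity between such integrals, valid for almost all frozen positions, passes to $\langle\cdots\rangle$ by Fubini's theorem and Propositions 1 and 2.

In $I$ we can vary $b$. The active fields and the integrated particles keep their charges as functions of $b$, while $ba_k$ and $b\bar a_k$ are held fixed for the spectators.

For separated currents $j_+,\bar j_-$, the integral $I$ is analytic near the whole axis $b>0$. Indeed, the exponents at the spectators are fixed and integrable. The singularity at an $H$ is $|w-z|^{2b^2-2}$. A group of $k\ge2$ particles approaching a $J$ has positive degree $b^2k(k-1)$, and a single particle is handled by the angular cancellation of 1b(iv). For large $b$, the particles repel each other so strongly that multiple collisions can be ignored.

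For $b<1$, the bounds (1.4) and (1.5) apply to $I$, with constants depending on the spectators, because they came from pointwise estimates. A small complex change of $b$ multiplies the estimated integrands by at most a small negative power of the mutual distances. This preserves their integrability, so integrals controlled by these bounds are analytic in $b$.

### 2b) The conservation laws.

**Proposition 3.** *In any correlation function, the forms $j_\pm$ and $\bar j_\pm$ are closed away from the other fields.*

Take first $b$ large. As a function of $z$, the integrand of $I[J_+(z)]$ has a double pole at each negative particle $w$. The leading coefficient is the integrand with $H_+(w)$. Logarithmic derivatives of (1.1) in a holomorphic coordinate are proportional to the charge $a$. The residue is therefore $\frac{2/b}{2/b-b}=\frac s{s-1}$ times $\partial_w$ of that coefficient.

Let $\chi$ be a smooth cut-off, equal to one near $z$, whose support avoids the spectators. Subtracting the polar parts leaves a holomorphic function of $z$, integrable in the particles by the maximum principle. So, up to a holomorphic term,
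$$I[J_+(z)]=\lambda\ {\rm p.v.}\!\int_Ud^2w\,\chi(w)\Big(\frac{I[H_+(w)]}{(z-w)^2}+\frac s{s-1}\,\frac{\partial I[H_+(w)]}{z-w}\Big).$$
For large $b$, $I[H_+(w)]$ is several times differentiable. Thus
$$\bar\partial I[J_+]=\pi\lambda\Big(\frac s{s-1}\,1_U\,\partial I[H_+]-\partial\big(1_U\,I[H_+]\big)\Big). \tag{2.1}$$
Inside $U$ the right side is $\nu\,\partial I[H_+]$. So $\oint I[j_+]=0$ on small contours. By analyticity this holds for all $b>0$.

It remains to cross the positive particles at the physical $b$. For $j=j_+$ or $\bar j_-$ we have
$$j(z)\,V_\alpha(0)=O(|z|^{-1/4}),\qquad b/2\le\alpha<1/b. \tag{2.2}$$
Indeed, the components of $j$ have electric charges $\alpha_0\pm b/2$. As $\kappa\to\alpha_0$, the exponent given by (1.4) and (1.5) tends to $2\alpha_0\alpha-\alpha^2-b^2/4$. This is concave in $\alpha$. Its values at the endpoints, $1-b^2$ and $b^{-2}-1-b^2/4$, both exceed $-1/4$.

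Near a positive particle, $I[j_+]$ is single-valued and obeys (2.2) with $\alpha=b$. Small circles around it contribute nothing. ∎

This proves part (A).

### 2c) The charges and their comultiplication.

**(i) The domain.** Let $\rho_k$ be the distance from $z_k$ to the nearest other field, without cut-off. Spread the magnetic charges over circles of radii $\rho_k/2$. The energy of a neutral distribution is positive, so
$$\mathcal M(X)\le\prod_k(\rho_k/2)^{-n_k^2/4b^2}. \tag{2.3}$$
A current at distance $\rho\geq1$ from all other points therefore costs $\rho^{-s/2}$. Since $s>2$, this is integrable along a line.

A *contour* is the graph of a piecewise linear function $t(x)$, oriented by increasing $x$. Take contours $\mathcal C_1,\dots,\mathcal C_p$ in $t<0$, each lying at later times than the next, and all later than the points of $X$. We require their $2p$ asymptotic directions to be distinct and to point into $t<0$. For any currents $j_i$, (1.4) and (2.3) give
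$$\big\|\,|j_1(z_1)\cdots j_p(z_p)X\rangle\big\|\le C\prod(1+|z_i|)^{-s/2},\qquad z_i\in\mathcal C_i .$$
So the vectors $\int_{\mathcal C_1}\!\cdots\int_{\mathcal C_p}|j_1\cdots j_pX\rangle$, $p\ge0$, exist. Their span $\mathcal D$ is dense.

**(ii) The charges.** On $\mathcal D$ we set
$$Q_\pm=\frac1{2\pi i}\int_{\mathcal C}j_\pm,\qquad \bar Q_\pm=-\frac1{2\pi i}\int_{\mathcal C}\bar j_\pm,$$
where $\mathcal C$ is a new contour, later than those already present. Arcs at distance $L$ contribute $O(L^{1-s/2})$. By Proposition 3, the choice of $\mathcal C$ is thus irrelevant, and the charges commute with translations.

In a matrix element, $\mathcal C$ can be moved across $t=0$. This gives the adjoint relations. It also shows that null vectors go to null vectors, so the operators are well defined. On the vacuum, $\mathcal C$ can be sent to $t=-\infty$, which gives zero. This proves part (B).

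**(iii) The comultiplication.** For products $Y_1,Y_2$ of fields $V_{a,\bar a}$, with total charges $\alpha(Y_i)$ and $n(Y_i)$, put
$$|Y_1\otimes Y_2\rangle_L=e^{i\pi\alpha(Y_1)n(Y_2)/b}\,|Y_1Y_2^L\rangle .$$
Part (C) means that the matrix elements of $Q$ between such vectors tend to those of $\Delta Q$ as $L\to\infty$.

Put the contour on $t=0$. By (2.3), the part at distance more than $\rho$ from both clusters is $O(\rho^{1-s/2})$, uniformly in $L$. Near each cluster, reorder the fields by (1.3) and apply Proposition 2. If the two groups are not separately neutral, $\mathcal M$ tends to zero.

The phases involving the electric charges of the states cancel against the prefactors. For a current whose $J$ has electric charge $\pm1/b$, there remains $e^{\mp i\pi n(Y_2)/b^2}$ near the first cluster and $e^{\pm i\pi n(Y_1)/b^2}$ near the second. This is part (C), with $q^{1/2}=e^{-i\pi/b^2}$.

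## 3. THE ALGEBRA OF THE CHARGES.

All matrix elements on $\mathcal D$ are absolutely convergent integrals. We may therefore fix the positions of the currents which belong to the two states.

### 3a) The Serre relations.

The reduction to a small circle is the argument of Felder and LeClair [3]. We supply the estimates it needs, and replace their dimension count by a continuation in $b$.

**(i) Reduction to a circle.** Fix the position $y$ of $j_-$. By (1.3), on the side $x\to+\infty$ the current $j_+$ passes $j_-$, $j_+j_-$ and $j_+j_+j_-$ with phases $q^2$, $1$ and $q^{-2}$. The Serre combination is the iterated commutator with these three phases. In each commutator the two contours can be joined on that side. We obtain three nested loops around $y$, coming from $x=-\infty$.

For the three points $z_i$, the factor $\mathcal M$ is $\prod_{i<j}|z_i-z_j|^s\prod_i O\big((1+|z_i|)^{-3s}\big)$. The first product compensates the factors $d_i^{-s/2}$ in (1.4). Hence the integrand is at most $C\prod(1+|z_i|)^{-s}$, even when the $z_i$ collide. We can thus collapse the loops onto a common tail and a common circle of radius $r$.

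Number the loops from the inside. The phases are those of $\prod(z_i-y)^{-2s}\prod_{i>j}(z_i-z_j)^{2s}$, with arguments in $(0,2\pi)$ measured from the tail. Consider the farthest point on the tail, if there is one. On the incoming strand of loop $j$ it carries the phase $q^{-2(3-j)}$. On the outgoing strand it carries $q^{-2(j-1)}$, with the opposite orientation.

The integral over the two other points is the same in all six cases, so the six terms cancel. Only the integral $S_r(y)$ with three points on the circle survives. The same cancellation, applied to a finite tail, shows that $S_r$ does not depend on $r$.

**(ii) Vanishing.** Consider $I[S_r(y)]$, with all four currents active. It is also independent of $r$, so we take $r$ small enough to exclude the spectators. It is then analytic in $b\in(0,1)$, and independent of $r$ for each such $b$.

The magnetic factor of the four currents has degree zero. By (1.4) and (1.5), $I[S_r]=O(r^e)$, with
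$$e=3-\kappa^2+\sum_{k=1}^4(2\kappa\alpha_k-\alpha_k^2).$$
Let $b\to1$ and $\kappa\to1/2$. The electric charges of the components of $j_+$ tend to $1$ or $0$, and those of $j_-$ to $-1$ or $0$. The limit of $e$ is at least $3-\frac14-2>0$.

So $I[S_r]=0$ for $b$ near $1$, and hence for all $b\in(0,1)$. This proves the Serre relations.

### 3b) The mixed commutators.

By (1.3), $j_+$ commutes with $\bar j_\pm$. Closing the two contours of $j_+$ around $y$ gives
$$[Q_+,\bar Q_\pm]=-\frac1{2\pi i}\int_{\mathcal C}\omega_\pm,\qquad \omega_\pm(y)=\frac1{2\pi i}\oint_{|z-y|=r}j_+(z)\,\bar j_\pm(y). \tag{3.1}$$
The forms $\omega_\pm$ are closed and independent of $r$.

In $\omega_+$, the magnetic factor $r^s$ compensates the two factors $r^{-s/2}$ of (1.4). So $\omega_+=O(r)$, and $[Q_+,\bar Q_+]=0$.

We now write $\omega=\omega_-$. Taking $r=|y|/2$ in (2.3), we get
$$\omega(y)=O(|y|^{1-s})\qquad\text{as }y\to\infty. \tag{3.2}$$

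**(i) A primitive for large $b$.** Let $v(y)=I[V_{2/b-b}(y)]$. We claim that
$$I[\omega]=dW,\qquad W=\frac{s\nu}{s-1}\,v. \tag{3.3}$$
Particles within $2|z-y|$ of $y$ give a relative error $O(|z-y|^{2b^2-2})$. For the others we use Taylor's formula. Thus $I[H_+\bar H_-]\to0$ as $z\to y$, and
$$I[J_+(z)\bar H_-(y)]=(z-y)^{-2}\Big(v+\frac s{s-1}(z-y)\partial v+o(|z-y|)\Big),$$
$$I[H_+(z)\bar J_-(y)]=(\bar z-\bar y)^{-2}\Big(v+(z-y)\partial v-\frac{\bar z-\bar y}{s-1}\,\bar\partial v+o(|z-y|)\Big).$$
The first expansion gives the $dy$ component of (3.3).

For the other component, keep a hole of radius $\epsilon$ around $\bar J_-(y)$. Since $J_+$ and $\bar J_-$ have no mutual singularity, (2.1) holds across the hole. Integrating it over $|z-y|<r$ gives
$$\oint_rI[j_+\bar J_-(y)]=s\nu\oint_\epsilon I[H_+\bar J_-(y)]\,d\bar z\ \longrightarrow\ 2\pi i\,\frac{s\nu}{s-1}\,\bar\partial v .$$
This proves (3.3).

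**(ii) Continuation of the primitive.** We use a standard fact of analytic regularization [13]. Consider $\int\phi\prod_{i<j}|z_i-z_j|^{e_{ij}}$, with one point fixed and $\phi$ smooth of compact support. For a subset $S$ of at least two points, let
$$\deg S=2(|S|-1)+\sum_{i<j\in S}e_{ij}.$$

*The integral is meromorphic in the exponents, and regular unless some $\deg S$ is a non-positive integer. Suppose that all such $S$ have degree zero, and that no two of them are nested or disjoint. Then each of them contributes a simple pole $1/\deg S$. Its residue is the integral over $S$ modulo translations and dilations, times the integral with $S$ collapsed to a point, both taken by continuation.*

The reason is that the real blow-up of the diagonals turns the integrand into $\prod r_S^{\deg S-1}dr_S$ times a smooth density, and only nested or disjoint $S$ meet at a corner. To apply this to $I$, we use a partition of unity, and treat the particles away from the collision as parameters.

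In $v$, the set made of $y$ and $k$ particles has degree $k((k+1)b^2-2)$. Sets of particles alone have positive degree. So $W$ is regular at every irrational $b^2>0$, and (3.3) holds there. When $y$ turns counterclockwise around a magnetic charge $n$, $W$ is multiplied by $q^{-2n}$.

Let $\ell,\ell'$ be loops with the same base point, enclosing magnetic charges $n$ and $1$. Start both with the same determination of $\omega$. The two integrals of $I[\omega]$ are $(q^{-2n}-1)W$ and $(q^{-2}-1)W$. Therefore, in any correlation function,
$$\int_\ell\omega=q^{1-n}[n]\int_{\ell'}\omega. \tag{3.4}$$
This identity no longer contains $W$. By continuity at fixed $R$, it holds for all $b<1$. By (3.2), the base point may be sent to infinity.

**(iii) The commutator.** For neutral $Z$, the form $\langle\omega(y)Z\rangle$ is single-valued near infinity. We start loops from infinity with this determination. Choose $Z'=\mu\mu^\dagger$ with $\langle Z'\rangle\ne0$, and define $c$ by
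$$-\frac q{2\pi i}\int_{\ell'}\langle\omega Z'\rangle=c\,\langle Z'\rangle, \tag{3.5}$$
where $\ell'$ comes from $x=+\infty$ and encloses $\mu$ only.

Apply (3.4) to $\langle\omega ZZ'^L\rangle$, with $\ell$ coming from $x=-\infty$ and enclosing some fields of $Z$. Let $L\to\infty$. The bound (3.2), measured from the relevant cluster, is uniform in $L$. Proposition 2 gives
$$-\frac1{2\pi i}\int_\ell\langle\omega Z\rangle=c\,q^{-n}[n]\,\langle Z\rangle .$$
Now take $Z=X^\dagger Y$, with $n(X)=n(Y)=n$. Closing $\mathcal C$ through $t=-\infty$ gives a loop around $Y$. At its starting point $X^\dagger\omega=q^n\omega X^\dagger$, by (1.3). Hence (3.1) gives $[Q_+,\bar Q_-]=c[T]$. This completes part (D).

## 4. THE CONSTANT OF THE ALGEBRA.

Formally, $c$ is proportional to $\langle V_{2/b-b}\rangle$ [5]. But $2/b-b>1/b$, so positivity says nothing about this expectation. We fuse this field with another one, chosen so that the product is an admitted field.

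### 4a) A Ward identity.

Let $N\ge1$ be an integer with $N<s<N+2$. Put
$$p=s-N-1,\qquad \alpha=Nb/2,\qquad \alpha'=2\alpha_0-\alpha.$$
Then $|p|<1$, and both charges lie in $(0,1/b)$. Define the positive number
$$c_N=\frac{\hat\lambda^{N+1}}{\Gamma(1+s)^2}\ \frac{\Gamma(1+p)\,\Gamma(1-p/s)}{\Gamma(1-p)\,\Gamma(1+p/s)} .$$

**Proposition 4.** *Let $Y$ be a product of electric fields, none of them on the ray from $0$ to $x=-\infty$. Then, integrating along this ray,*
$$c_N\langle V_{\alpha'}(0)Y\rangle=c\,\langle V_\alpha(0)Y\rangle+\frac{\sin\pi s}\pi\int_0^\infty\langle\omega\,V_\alpha(0)Y\rangle . \tag{4.1}$$

**(i) Behaviour at the origin.** The current $j_+$ is single-valued around $V_\alpha(0)$, since $2\alpha/b=N$. By (2.2) its contour can cross the origin. For small $y$ we can thus compute $\omega(y)$ with a fixed circle enclosing both $y$ and $0$. Then (2.2), applied to $\bar j_-$, gives
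$$\omega(y)V_\alpha(0)=O(|y|^{-1/4}).$$
This holds both for $I$ and for the full correlation functions. In particular, for irrational $b^2$, the primitive $W(y)$ has a limit $W(0)$.

**(ii) The limit.** Let $\chi$ be a smooth cut-off near the origin. Then $2\pi W(0)$ is the residue at $u=0$ of
$$\int d^2y\,\chi(y)\,|y|^{u-2}\,W(y).$$
As a primitive of $I[\omega]$, $W$ grows at most like a power of $1/|y|$, locally uniformly in $b$ away from its poles. So, for large ${\rm Re}\,u$, continuation in $b$ commutes with this integral. We may therefore apply 3b(ii) to the joint integral over $y$ and the particles.

The set made of $0$, $y$ and $k$ particles has degree
$$u+(N-k)\big(2-(k+1)b^2\big).$$
Sets which do not contain $y$ have positive degree, and those containing $y$ but not $0$ have irrational degree. So only the sets with $k=N$ give a pole at $u=0$. No two of them are nested or disjoint, and each collapses to $V_{\alpha'}(0)$. Hence $W(0)=K\,I[V_{\alpha'}(0)]$, with
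$$K=\frac{s\nu}{s-1}\,\frac{\lambda^N}{N!}\int\prod_{i=1}^Nd^2w_i\,|w_i|^{2A}|1-w_i|^{2B}\prod_{i<j}|w_i-w_j|^{4g},$$
where $g=1/s$, $A=-Ng$ and $B=2g-2$. By the Dotsenko–Fateev formula [14], the continued integral equals
$$N!\,\pi^N\prod_{j=0}^{N-1}\frac{\gamma((j+1)g)}{\gamma(g)}\,\gamma(1+A+jg)\,\gamma(1+B+jg)\,\gamma\big(-1-A-B-(N-1+j)g\big).$$
Using $\gamma(1-x)=1/\gamma(x)$ and $\gamma(x-1)=-\gamma(x)/(1-x)^2$, the product telescopes:
$$K=(-1)^Ng\,\Big(\frac{\pi\lambda}{\gamma(g)}\Big)^{N+1}\gamma\big((N+1)g\big)\prod_{j=1}^{N+1}(1-jg)^{-2}.$$
Since $\prod_{j=1}^{N+1}(1-jg)=s^{-N-1}\Gamma(s)/\Gamma(p)$, Euler's reflection formula gives $-K\sin(\pi s)/\pi=c_N$.

**(iii) Elimination of $W$.** Insert $Z'^L$, and let $\ell_0$ be a loop from $0$ around $\mu$. The integral of $I[\omega]$ along it is $(q^{-2}-1)W(0)$. Therefore
$$-\frac q{2\pi i}\int_{\ell_0}\langle\omega V_\alpha YZ'^L\rangle=c_N\langle V_{\alpha'}YZ'^L\rangle .$$
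By (i), the integral converges absolutely and locally uniformly in $b$. So the identity extends, first at fixed $R$, to all $s\in(N,N+2)$.

Deform $\ell_0$ into the ray, a loop from infinity around $\mu$, and the reversed ray. The ray gets the total coefficient $1-q^{-2}$. Letting $L\to\infty$, and using (3.5) and Proposition 2, we obtain (4.1). ∎

### 4b) Positivity and exact values.

**(i) A lower bound.** For $0<\alpha''<1/b$ and any integer $k\geq0$,
$$\langle V_{\alpha''}(0)V_{-\alpha''}(iL)\rangle\ge C^{-1}L^{-2(\alpha''-kb)^2},\qquad L\ge4. \tag{4.2}$$
Indeed, by the Ginibre inequalities we may confine the gas to the unit discs around the two fields. Its partition function is then bounded independently of $L$ and $R$, by 1b(ii). In the numerator, keep only the term with $k$ negative particles in the first disc and $k$ positive ones in the second, and let $R\to\infty$.

The same argument gives $\langle V_{kb}\rangle>0$ for $kb<1/b$.

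**(ii) Integer $s$.** Take $N=s-1$. Then $\alpha'=\alpha$ and the last term of (4.1) vanishes. With $Y=V_{-\alpha}(iL)$, (4.2) gives $c=c_N=\hat\lambda^s/\Gamma(1+s)^2$.

**(iii) Non-integer $s$.** Take $N$ even and $Y=V_{-\alpha'}(iL)$. We estimate the integral in (4.1).

For $|y|\le L/4$, compute $\omega(y)$ on the circle $|z|=L/2$. The magnetic factor is $O(L^{-s})$, so the integrand is at most $CL^{1-s}\max(1,|y|^{-1/4})$. For $|y|>L/4$, use (3.2). Altogether the integral is $O(L^{2-s})$.

Suppose that $c=0$. Then $\langle V_{\alpha'}(0)V_{-\alpha'}(iL)\rangle=O(L^{2-s})$.

Let $\eta$ be the distance from $s$ to the integers, so that $0<\eta\le\min(\frac12,s-2)$. Since $\alpha'/b=s-1-N/2$, (4.2) bounds the same function from below by $C^{-1}L^{-2b^2\eta^2}$. But
$$2b^2\eta^2\le b^2\eta<s-2,$$
which is a contradiction. Hence $c\neq0$.

Now take $Y=1$. The circle defining $\omega$ can be sent to infinity, so the integral in (4.1) vanishes. For every allowed $N$,
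$$c\,\langle V_\alpha\rangle=c_N\langle V_{\alpha'}\rangle. \tag{4.3}$$
For even $N$, we have $\langle V_\alpha\rangle>0$ and $\langle V_{\alpha'}\rangle\ge0$. Thus $c>0$, and both expectations are positive.

**(iv) Half-integer $s$.** The two allowed values of $N$ have $p=\pm\frac12$, and they exchange $\alpha$ and $\alpha'$. Multiplying the two relations (4.3) gives $c^2=\hat\lambda^{2s}/\Gamma(1+s)^4$. This completes part (E) and the proof of the Theorem.

**Remark.** For every $b<1$, (4.3) with even $N$, or the result of (ii), determines $c$ from convergent quantities. If $c$ is given the value proposed in [5], then (4.3) becomes a special case of the reflection relations proposed by Fateev, Lukyanov, Zamolodchikov and Zamolodchikov [15].

## 5. CONCLUSIONS.

Throughout the attractive regime, the sine-Gordon theory defined by its Coulomb gas carries the quantum affine symmetry described in [1], with all its relations and with a non-zero constant.

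**What is not proved here.** The restriction $b<1$ enters twice. It makes the gas stable at short distances, and it makes the decay (2.3) integrable along a line. The range $1\le b^2<2$ needs a new argument at both places. We have evaluated $c$ in closed form only when $4/b^2$ is an integer. We have not treated the Yangian charges of the massive current algebras, nor Bernard's conjecture that the local and non-local charges together form a complete symmetry algebra.
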